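\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{ass}[theorem]{Assumption}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\X}{\mathbb X}
\newcommand{\Lat}{\mathbb L}
\newcommand{\D}{\mathbb D}
\newcommand{\B}{\mathbb B}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\RG}{\mathcal R}
\newcommand{\Sg}{\mathcal S}
\newcommand{\Op}{\mathcal O}
\newcommand{\Ban}{\mathfrak X}
\newcommand{\ve}{\varepsilon}
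\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\lVert#1\rVert}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Complete heavy traffic expansions]{On complete heavy traffic expansions for stochastic networks in the orthant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The stationary law of a queueing network at distance $\ve$ from critical load is approximated by that of a reflected Brownian motion in the orthant. For a single queue, this approximation is known to be the first term of a complete asymptotic series. We prove that a complete series exists for networks, in every dimension. The result covers a class of Markov modulated random walks with a Lipschitz Skorokhod map, which includes generalized Jackson networks with phase-type distributions. The Laplace transform of the scaled queue length, its moments, and their sensitivities of every order with respect to the rates all have expansions, to arbitrary accuracy, in the functions $\ve^\lambda(\log\ve)^k$. The exponents lie in a discrete set that depends only on the covariance and reflection matrices. They need not be integers: for two queues in tandem, every real part in $(1,2)$ occurs. The proof constructs an exact renormalization map on a Banach algebra of kernels on the orthant and shows that it is compact.
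\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

Reflected Brownian motion (RBM) in the orthant is the standard model of a heavily loaded queueing network \cite{HR,Reiman}. It is the image of a Brownian motion under a Skorokhod map (SM), and when this map is Lipschitz its dependence on the data is well understood. Lipshutz and Ramanan \cite{LR18} identified the directional derivatives of such maps, and used them in \cite{LR19,LR21} to differentiate reflected diffusions and stationary expectations with respect to the drift, covariance and directions of reflection. In applications, these quantities stand in for the performance measures and sensitivities of a network at a small positive distance $\ve$ from critical load. We ask how the true quantities depend on $\ve$.

For a single queue there is a complete answer. Siegmund \cite{Siegmund} found the first correction to the Brownian approximation. Chang and Peres \cite{CP}, in the Gaussian case, and Blanchet and Glynn \cite{BG}, in general, obtained the whole series in powers of $\ve$; see \cite{CMM} for a recent approach to higher order approximations. For generalized Jackson networks, the leading term was justified by Gamarnik and Zeevi \cite{GZ}, Budhiraja and Lee \cite{BL09}, and Braverman, Dai and Miyazawa \cite{BDM}. Going further is difficult because of the edges and corners of the orthant. The usual method expands a solution of the Poisson equation of the RBM in a Taylor series, but solutions of such equations need not be $C^2$ at a corner \cite{LZ}. Braverman and Scully \cite{BS} list the derivative bounds needed for a first error estimate as an open problem, even for two queues in tandem. In two dimensions, certain walks can be solved by complex analysis \cite{FIM,FH}, and such methods have produced full expansions for some walks killed on leaving the quadrant \cite{ENR}. We know of no expansion to all orders for networks without an explicit solution.

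Our aim is to establish such an expansion in every dimension. We do not construct boundary layers along the faces, edges and corners. Instead, we describe the network at spatial scale $L$ by an effective kernel on $\Z_+^J$. The kernel at scale $2L$ is an explicit rational function of the kernel at scale $L$, and the RBM provides a fixed point of this map. On a suitable Banach algebra the map is holomorphic and compact. Consequently, any polynomial rate of convergence to the fixed point improves itself to a complete expansion. The Lipschitz property of the SM supplies the initial rate.

The effective kernels are a non-reversible version of the block spin transformations of Bell and Wilson \cite{BW} and Gaw\c{e}dzki and Kupiainen \cite{GK}; renormalization was applied to random walks in \cite{BK}. The principle that corrections to a scaling limit are generated by the eigenvalues of the linearized transformation is due to Wegner \cite{Wegner}. The work here consists in making this principle rigorous in the presence of oblique reflection and corners of every codimension. Our contributions are the following:
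\begin{itemize}
\item A complete expansion of the stationary Laplace transform, with exponents that depend only on the covariance and reflection matrices (Theorem \ref{thm:main}).
\item Complete expansions of moments, of their sensitivities of all orders, and of joint idleness probabilities (Corollary \ref{cor:sens}).
\item A proof that the power series of the one-dimensional theory does not survive, already for two queues in tandem (Proposition \ref{prop:tandem}).
\end{itemize}
The exponents are described through the eigenvalues of explicit compact operators built from the RBM. We do not determine which of them carry nonzero coefficients, and we do not claim that the series converges.

\subsection{Outline of the paper}

Section \ref{sec:model} introduces the model and Section \ref{sec:main} states the results. Section \ref{sec:estimates} contains two probabilistic estimates. The effective kernels are constructed in Section \ref{sec:kernels} and the renormalization map is studied in Section \ref{sec:rg}. The main theorem is proved in Section \ref{sec:proof}. Appendix \ref{apdx:approx} proves an approximation lemma, and Appendix \ref{apdx:tandem} treats the tandem network.

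\subsection{Notation}

Let $G\doteq\R_+^J$, $F_i\doteq\{x\in G:x_i=0\}$ and $\Lat\doteq\Z_+^J$. We write $|x|$ for the $\ell^1$ norm, $|x|_\infty$ for the maximum norm, $e_i$ for the coordinate vectors and a prime for the transpose of a matrix. Inequalities, minima and positive parts of vectors are taken componentwise. The symbol $\one$ denotes a vector or function with all values equal to one, and $1$ also denotes an identity operator. Kernels act on functions to their right and on measures to their left. For a complex Banach space $\Ban$, $H^\infty(\Op;\Ban)$ is the space of bounded holomorphic maps from $\Op$ to $\Ban$. The positive constants $C$, $c$ and $\gamma$ may change from line to line. They never depend on $\ve$, on the scale $L$ or on the initial state.

\section{Networks in heavy traffic}\label{sec:model}

\subsection{The Skorokhod map}

Let $R$ be a $J\times J$ matrix with columns $d_1,\dots,d_J$, the directions of reflection. Given a c\`adl\`ag path $\xi$ with $\xi(0)\in G$, the Skorokhod problem asks for a path $z=\xi+R\ell$ in $G$, where each $\ell_i$ is c\`adl\`ag and nondecreasing, $\ell_i(0)=0$, and $\int z_i\,d\ell_i=0$.

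\begin{ass}\label{ass:lip}
The matrix $R$ is invertible, the problem has a unique solution $z=\Gamma(\xi)$ for every $\xi$, and $\Gamma$ is Lipschitz in the supremum norm on $[0,T]$, with a constant independent of $T$.
\end{ass}

This holds under the geometric conditions used in \cite{LR18}, when the directions are linearly independent; see \cite{DI,DR}. In particular, it holds if $R=1-\Theta'$ for a nonnegative matrix $\Theta$ of spectral radius less than one \cite{HR}.

The RBM with drift $b$ and positive definite covariance $\Sigma$, started at $x$, is $Z\doteq\Gamma(x+B)$, where $B$ is a Brownian motion with these parameters. We use the following result of Budhiraja and Lee \cite{BL07}, in which $W$ is the Lyapunov function of \cite{ABD}. The statement for one $\delta$ implies it for all smaller $\delta$, by Jensen's inequality in the drift criterion.

\begin{prop}\label{prop:ergodic}
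Suppose $R^{-1}b<0$. Then the RBM has a unique stationary law $\pi$. There are a Lipschitz function $W$ on $G$, positively homogeneous of degree one with $W(x)\geq c|x|$, and $\delta_1>0$ such that the following holds for each $\delta\in(0,\delta_1]$. With $w\doteq e^{\delta W}$, we have $\pi(w)<\infty$ and
$$|\E_xg(Z(u))-\pi(g)|\leq Ce^{-cu}w(x)\qquad\text{for all }u\geq0\text{ and }|g|\leq w.$$
\end{prop}

\subsection{The network model}

Fix a finite set $E$ of phases and a vector $m\in\N^J$ of thresholds. The network is a Markov chain $(Q,Y)$ on $\X\doteq\Lat\times E$ that jumps from $(q,y)$ to $(q+z,y')$ at rate $r_\zeta(q,y;z,y')$. Here $z$ ranges over a finite set and $\zeta$ is a parameter near $0\in\R^M$. We require that the rates depend on $q$ only through $q\wedge m$ and are real analytic in $\zeta$, and that each rate is either identically zero or positive at $\zeta=0$. The generator is denoted by $\G_\zeta$. It is a bounded operator on $\ell^\infty(\X)$, and is also defined for small complex $\zeta$.

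The \emph{free chain} is the chain on $\Z^J\times E$ with rates $r_0(m,y;z,y')$.

\begin{ass}\label{ass:irred}
The free chain is irreducible.
\end{ass}

The next assumption says that $\zeta=0$ is critical and that the boundary pushes in the directions $d_i$. Let $I(q)\doteq\{i:q_i<m_i\}$.

\begin{ass}\label{ass:drift}
There is a function $\chi:E\to\R^J$ such that, with $\Delta\doteq z+\chi(y')-\chi(y)$, the vector
$$v(q,y)\doteq\sum_{z,y'}r_0(q,y;z,y')\Delta$$
is zero if $I(q)=\emptyset$, and is otherwise a nonzero element of the convex cone generated by $\{d_i,i\in I(q)\}$.
\end{ass}

Let $\varpi$ be the stationary law of the phase of the free chain. For $\beta\in\R^M$, set
$$\Sigma\doteq\sum_{y,z,y'}\varpi(y)r_0(m,y;z,y')\Delta\Delta',\qquad b(\beta)\doteq\sum_{y,z,y'}\varpi(y)\,\beta\cdot\nabla_\zeta r_\zeta(m,y;z,y')\big|_{\zeta=0}\,\Delta.$$
By Assumption \ref{ass:irred}, $\Sigma$ is positive definite. We call $\beta$ \emph{stable} if $R^{-1}b(\beta)<0$, and then write $\pi_\beta$ for the stationary law of the RBM with drift $b(\beta)$. The heavy traffic regime is $\zeta=\ve\beta$, with $\beta$ stable and $\ve\downarrow0$.

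\begin{ex}[Generalized Jackson networks]\label{ex:gjn}
Consider $J$ single-server stations with phase-type interarrival and service times and a routing matrix $\Theta$ of spectral radius less than one. Suppose that every traffic intensity equals one at $\zeta=0$. The parameter may enter any of the positive rates and routing probabilities. Take $m=\one$ and regard each arrival stream and each server as a clock $k$ with a phase $y_k$. An idle server holds the phase in which its next service will begin, and phases that are never visited are discarded.

Let $c_k$ be the reciprocal of the mean duration of clock $k$, let $g_k(y_k)$ be its mean remaining duration, and let $n_k$ be the mean jump of $Q$ when it rings. With $\chi(y)=-\sum_kc_kg_k(y_k)n_k$, a running clock contributes $c_kn_k$ to $v$. Critical load means that $\sum_kc_kn_k=0$. Hence $v=\sum_{i\in I(q)}\mu_id_i$, where $\mu_i$ is the service rate and $R=1-\Theta'$. The possible jumps generate $\Z^J$ as a group, since every station receives customers. They also generate it as a semigroup, since a combination of all of them with positive weights vanishes. Finally, a clock can return to any of its phases after exactly one ring. Thus all three assumptions hold.
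\end{ex}

The model also allows stations with $m_i$ exponential servers, and parallel queues with simultaneous arrivals, for which $R$ is the identity.

\section{Main results}\label{sec:main}

Assumptions \ref{ass:lip}, \ref{ass:irred} and \ref{ass:drift} are in force from now on. We write $\P_\zeta$ and $\E_\zeta$ for stationary probabilities and expectations of the network.

\subsection{The complete expansion}

\begin{defn}
Let $\Lambda\subset\{\Re\lambda>0\}$ have finitely many points in each half plane $\{\Re\lambda\leq A\}$. A function $f_\ve$ with values in a Banach space has a \emph{complete $\Lambda$-expansion} with leading term $f_0$ if there are polynomials $c_\lambda$, with coefficients in that space, such that for every $A>0$,
$$f_\ve=f_0+\sum_{\lambda\in\Lambda,\ \Re\lambda\leq A}\ve^\lambda c_\lambda(\log\ve)+O(\ve^A)\qquad\text{as }\ve\downarrow0.$$
\end{defn}

\begin{theorem}\label{thm:main}
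There is a set $\Lambda$ as above, closed under addition and depending only on $\Sigma$ and $R$, with the following property. Let $\beta_0$ be stable, and let $\theta_0\in\C^J$ satisfy $\Re\theta_0\leq0$. Then there is a complex neighborhood $\Op$ of $(\beta_0,\theta_0)$ such that:
\begin{itemize}
\item[1.] For small $\ve>0$ and $(\beta,\theta)\in\Op$ with $\beta$ real, the network with $\zeta=\ve\beta$ has a unique stationary law. The transforms
$$f_\ve(\beta,\theta)\doteq\E_{\ve\beta}\big[e^{\ve\theta\cdot Q}\big],\qquad f_0(\beta,\theta)\doteq\int_Ge^{\theta\cdot x}\pi_\beta(dx)$$
are finite and extend to elements of $H^\infty(\Op;\C)$.
\item[2.] In $H^\infty(\Op;\C)$, the function $f_\ve$ has a complete $\Lambda$-expansion with leading term $f_0$.
\end{itemize}
\end{theorem}

The set $\Lambda$ is defined in \eqref{eq:Lambda}, and the proof is completed in Section \ref{sec:proof}. It has four steps. First, we encode the network at scale $L$ by a kernel $H_L$, and show that $H_L$ converges to a Brownian kernel $H_*$ at a polynomial rate (Proposition \ref{prop:conv}). Second, we show that $H_{pL}=\RG_p(H_L)$ for $p=2,3$, where $\RG_p$ has a compact derivative at $H_*$. This gives a complete expansion of $H_{p^n}$ in $n$ (Proposition \ref{prop:orbit}). Third, we express $f_\ve$ as a holomorphic function of $H_L$, with $L$ of order $1/\ve$. The resulting coefficients could a priori be arbitrary periodic functions of $\log\ve$. The last step excludes this by comparing the bases $2$ and $3$.

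\subsection{Sensitivities and idleness probabilities}

Since the expansion is uniform on a complex neighborhood, it can be differentiated.

\begin{cor}\label{cor:sens}
Let $\beta$ be stable.
\begin{itemize}
\item[1.] For all multi-indices $j$ and $k$, the quantity
$$\ve^{|j|+|k|}\,\partial_\zeta^k\,\E_\zeta[Q^j]\Big|_{\zeta=\ve\beta}$$
has a complete $\Lambda$-expansion with leading term $\partial_\beta^k\int x^j\pi_\beta(dx)$.
\item[2.] For every nonempty $I\subseteq\{1,\dots,J\}$, the probability $\P_{\ve\beta}(Q_i=0\text{ for all }i\in I)$ has a complete $\Lambda$-expansion with leading term zero.
\end{itemize}
\end{cor}

\begin{proof}
The quantity in part 1 is $\partial_\beta^k\partial_\theta^jf_\ve(\beta,0)$, so Cauchy's estimates apply. For part 2, let $p_\ve$ be the probability in question, and halve all rates out of the states with $q_i=0$ for all $i\in I$. The new network satisfies our assumptions, with the same $\Sigma$, $R$ and $b$. Its stationary law is obtained by doubling the mass of these states and normalizing. At $\theta=-e_i$, with $i\in I$, its transform is therefore $\tilde f_\ve=(f_\ve+p_\ve)/(1+p_\ve)$. Thus $p_\ve=(\tilde f_\ve-f_\ve)/(1-\tilde f_\ve)$. The claim follows because $f_0(\beta,-e_i)<1$ and $\Lambda$ is closed under addition.
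\end{proof}

For $|k|=1$, the leading term in part 1 is a drift sensitivity of the kind studied in \cite{LR21}.

\subsection{Non-integer exponents}

Consider two stations in tandem with exponential service times of mean one. Customers arrive at the first station at rate $1-\ve$. Their interarrival law is a rescaling of a fixed phase-type law with squared coefficient of variation $\varsigma>1$. Set $\varrho\doteq\sqrt{1+2\varsigma}$ and
\begin{equation}\label{eq:alpha}
\alpha\doteq\frac{\arctan(\varsigma/\varrho)-\arctan(1/\varrho)}{\arctan\varrho}.
\end{equation}
As $\varsigma$ ranges over $(1,\infty)$, $\alpha$ ranges over $(0,1)$.

\begin{prop}\label{prop:tandem}
In this network, the stationary probability that $Q=0$ is $\ve^{2-\alpha+o(1)}$. Hence the first nonzero terms in its complete expansion have $\Re\lambda=2-\alpha$.
\end{prop}

The proof is in Appendix \ref{apdx:tandem}. Halving the rates at the origin divides every moment of positive order by $1+\P(Q=0)$. So Theorem \ref{thm:main} is false with integer exponents, even for mean queue lengths. An exactly solvable precedent is the symmetric model of Flatto and Hahn \cite{FH}, which is empty with probability $\ve^{3/2}$.

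\section{Two estimates for the network}\label{sec:estimates}

For a large integer $L$ and $t\in\R^M$ with $|t|\leq1$, consider the network with $\zeta=t/L$, started from an arbitrary state. Set
$$X_L(u)\doteq Q(L^2u)/L,\qquad D_T\doteq\sup_{u\leq T}|X_L(u)-X_L(0)|.$$
The first estimate is an invariance principle with a crude rate. It is proved in Appendix \ref{apdx:approx}.

\begin{lem}\label{lem:approx}
For all $T\geq0$ the following hold.
\begin{itemize}
\item[(i)] $\E e^{\kappa D_T}\leq Ce^{C\kappa T}$ for $0\leq\kappa\leq1$.
\item[(ii)] Let $Z$ be the RBM with drift $b(t)$ started at $X_L(0)$. If $\varphi$ is a functional of paths on $[0,T]$ that is bounded by one and $1$-Lipschitz in the supremum norm, then
$$|\E\varphi(X_L)-\E\varphi(Z)|\leq C(1+T)L^{-\gamma}.$$
\end{itemize}
\end{lem}

The second estimate says that the resolvent of the critical network is smoothing.

\begin{lem}\label{lem:osc}
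There are $C_0,\gamma_0>0$, depending only on $\Sigma$ and $R$, and $r_0<\infty$ such that the following holds. If $\omega>0$, $g:\X\to[-1,1]$ and $f=\omega(\omega-\G_0)^{-1}g$, then for all integers $r\geq r_0$,
$$|f(q,y)-f(q',y')|\leq C_0(r\sqrt\omega)^{\gamma_0}\qquad\text{whenever }|q-q'|_\infty\leq r.$$
\end{lem}

\begin{proof}
Distances in this proof are in the maximum norm, and $r$ is large. Fix $q$ and let $\B(r)$ be the set of states within distance $r$ of $q$. The \emph{common mass} of two measures is the mass of their minimum.

By the invariance principle, there is $\vartheta\in(0,1)$ such that the free chain moves by more than $r$ within time $\vartheta r^2$ with probability at most $1/8$. By the local limit theorem for irreducible Markov modulated walks \cite{KS}, the law of the free chain at time $u$ is within $o(1)$, in total variation, of the product of $\varpi$ and a discretized Gaussian law with covariance $u\Sigma$. Hence there is $\eta\in(0,1)$ such that the laws at time $\vartheta r^2$, from two states at distance at most $2\eta r$, have common mass at least $3/4$. Both $\vartheta$ and $\eta$ depend only on $\Sigma$.

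Let $\B^*$ be the set of states within $\eta r$ of $q+3r\one$. Started in $\B^*$, the network agrees with the free chain until it has moved by more than $r$. So, for the network killed on leaving $\B(5r)$, the laws at time $\vartheta r^2$ from any two states of $\B^*$ have common mass at least $1/2$.

A linear path in $G$ is its own image under $\Gamma$. By the Lipschitz property, a driftless RBM started within distance one of $x\in G$ therefore stays within distance $4$ of $x$ during $[0,1]$, and ends within $\eta/2$ of $x+3\cdot\one$, with probability at least some $\eta_1(\Sigma,R)>0$. By Lemma \ref{lem:approx}(ii), the network started in $\B(r)$ stays in $\B(5r)$ and is in $\B^*$ at time $r^2$ with probability at least $\eta_1/2$. Thus the killed laws at time $(1+\vartheta)r^2$, from any two states of $\B(r)$, have common mass at least $\eta_1/4$.

Apply Dynkin's formula up to the earlier of this time and the exit time from $\B(5r)$. Since $|\G_0f|\leq2\omega$, we obtain
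$$\osc_{\B(r)}f\leq(1-\eta_1/4)\osc_{\B(6r)}f+8\omega r^2.$$
Iterating up to a radius of order $\omega^{-1/2}$, and using $|f|\leq1$, proves the lemma.
\end{proof}

\section{Effective kernels}\label{sec:kernels}

\subsection{A Banach algebra of kernels on the orthant}

We use spaces whose points $\xi$ have a position in $G$ and which carry shifts $\sigma_i$ that add $e_i$ to the position. These are $G$, the lattice $\Lat$, and the spaces $\X$ and $\Lat$ \emph{at scale $L$}. At scale $L$, the position of $q$ is $q/L$ and $\sigma_i$ adds $Le_i$ to $q$.

Let $X(\xi,d\xi')$ be a complex kernel between two such spaces, and let $x,x'$ be the positions of $\xi,\xi'$. Let $X^{(i)}(\xi,\cdot)$ be the image of $X(\sigma_i\xi,\cdot)$ under $\sigma_i^{-1}$; it may charge positions with $x_i'\in[-1,0)$. Define
$$\rho_i(x,x')\doteq|x_i|+|x_i'|+\sum_{j\neq i}|x_j-x_j'|,$$
the length of the shortest path from $x$ to $x'$ that touches $\{x_i=0\}$. For $\kappa\geq0$, set
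$$\norm X_\kappa\doteq\sup_\xi\int e^{\kappa|x-x'|}|X|(\xi,d\xi'),\qquad[X]_\kappa\doteq\max_i\sup_\xi\int e^{\kappa\rho_i(x,x')}|X^{(i)}-X|(\xi,d\xi').$$
Finiteness of $[X]_\kappa$ says that $X$ is invariant under the $i$th shift, up to an error that is exponentially small in the distance to $F_i$. For $\kappa>0$, let $\A_\kappa$ be the Banach space of kernels on $\Lat$ with norm $\norm X_\kappa+[X]_\kappa$.

\begin{lem}\label{lem:algebra}
\begin{itemize}
\item[(i)] We have $\norm{XX'}_\kappa\leq\norm X_\kappa\norm{X'}_\kappa$ and $[XX']_\kappa\leq[X]_\kappa\norm{X'}_\kappa+\norm X_\kappa[X']_\kappa$ for kernels $X,X'$. In particular, if $\norm X_\kappa<1$ and $[X]_\kappa<\infty$, then the Neumann series of $(1-X)^{-1}$ converges in both senses.
\item[(ii)] The function $\kappa\mapsto\log\norm X_\kappa$ is convex.
\item[(iii)] If $X$ is in the unit ball of $\A_{2\kappa}$ and all its entries are at most $\delta\leq1$ in modulus, then its norm in $\A_\kappa$ is at most $C\delta^\gamma$.
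\item[(iv)] The inclusion of $\A_{2\kappa}$ in $\A_\kappa$ is compact.
\end{itemize}
\end{lem}

\begin{proof}
For (i), write $(XX')^{(i)}-XX'=(X^{(i)}-X)X'^{(i)}+X(X'^{(i)}-X')$, and note that $\rho_i$ is $1$-Lipschitz in each argument. It follows that $[X^n]_\kappa\leq n[X]_\kappa\norm X_\kappa^{n-1}$. Part (ii) is H\"older's inequality.

For (iii), split each sum according to whether $|x-x'|$, respectively $\rho_i(x,x')$, exceeds $n$. This gives the bound $Ce^{-\kappa n}+C\delta(1+n)^Je^{\kappa n}$. Take $e^{\kappa n}=\delta^{-1/3}$.

For (iv), let $X$ be in the unit ball of $\A_{2\kappa}$. The entry $X(x,x+z)$ is at most $e^{-2\kappa|z|}$ in modulus. It changes by at most $Ce^{-2\kappa n}$ if $x$ is replaced by $x\wedge n\one$. So any sequence in the ball has a subsequence whose entries converge uniformly, and (iii) applies to its differences.
\end{proof}

\subsection{Construction of the kernels}

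Fix a phase $y_0$, and let $\phi(x)\doteq\prod_i(1-|x_i|)^+$. For $g$ on $\X$, $h$ on $\Lat$ and $s\in\C^J$, define
$$S_Lg(x)\doteq g(Lx,y_0),\qquad P_{L,s}h(q,y)\doteq\sum_{x\in\Lat}\phi(q/L-x)e^{s\cdot(q/L-x)}h(x).$$
Put $P_L\doteq P_{L,0}$ and $\Pi_L\doteq P_LS_L$. Thus $S_L$ samples on a grid of mesh $L$, and $P_L$ is multilinear interpolation from that grid. The same formulas without phases define operators $\bar S_p$, $\bar P_{p,s}$, $\bar P_p$ and $\bar\Pi_p$ on $\Lat$. Here and below, $p\in\{2,3\}$. Multilinear interpolation reproduces multilinear functions, so
\begin{equation}\label{eq:refine}
S_LP_L=1,\quad S_{pL}=\bar S_pS_L,\quad P_{pL,s}=P_{L,s/p}\bar P_{p,s},\quad\Pi_{pL}=P_L\bar\Pi_pS_L.
\end{equation}
With $\mathsf e_s(x)\doteq e^{s\cdot x}$, we also have
\begin{equation}\label{eq:exp}
P_{L,s}\mathsf e_s(q,y)=e^{s\cdot q/L}.
\end{equation}
When $\X$ is taken at scale $L$, the kernels $S_L$ and $P_{L,s}$ have bounded range and commute with the shifts.

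Fix $a>0$, depending only on $\Sigma$ and $R$, such that $C_0(3\sqrt a)^{\gamma_0}\leq1/100$. Put $a_L\doteq a/L^2$. For small $t\in\C^M$, define
$$U_L(t)\doteq a_L(a_L-\G_{t/L})^{-1},\qquad T_L\doteq(1-\Pi_L)U_L,\qquad V_L\doteq U_L(1-T_L)^{-1}.$$
Since $a_L\Pi_L-\G_{t/L}=(1-T_L)(a_L-\G_{t/L})$, we have
\begin{equation}\label{eq:V}
V_L(t)=a_L(a_L\Pi_L-\G_{t/L})^{-1}.
\end{equation}
The \emph{effective kernels} are the kernels on $\Lat$ given by
$$H_L(t,s)\doteq S_LV_L(t)P_{L,s},\qquad K_L(t)\doteq H_L(t,0).$$
They need not be positive, but $T_L\one=0$ gives $V_L\one=\one$ and $K_L\one=\one$. Finally, set
$$C_p\doteq1-p^{-2}\bar\Pi_p,\qquad\D\doteq\{(t,s)\in\C^M\times\C^J:|t|_\infty<t_0,\ |s|_\infty<1\}.$$

\begin{lem}\label{lem:bounds}
There are $\kappa,t_0>0$ such that, for all large $L$, these operators are defined on $2\D$, the norm of $H_L$ in $H^\infty(2\D;\A_{2\kappa})$ is at most $C$, and
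$$\norm{T_L(t)}_\kappa\leq\tfrac12,\qquad\norm{C_pK_L(t)}_\kappa\leq\tfrac{19}{20}\qquad\text{for }|t|_\infty<2t_0.$$
\end{lem}

\begin{proof}
Expectations in this proof refer to $\zeta=0$. Let $\mathcal E_u$ be the likelihood ratio on $[0,u]$ of the chain with parameter $\zeta$. It is the product of $r_\zeta/r_0$ over the jumps, multiplied by $\exp(-\int_0^u\sum_{z,y'}(r_\zeta-r_0))$. This expression is holomorphic in $\zeta$, and $e^{u\G_\zeta}g=\E[\mathcal E_ug(Q(u),Y(u))]$ also for complex $\zeta$. The process $\mathcal E$ is a martingale whose relative jumps are $O(|\zeta|)$ and occur at bounded rate. Hence $\E|\mathcal E_u|^2\leq e^{C|\zeta|^2u}$. For $\zeta=t/L$ and small $\kappa_1$, the Cauchy--Schwarz inequality and Lemma \ref{lem:approx}(i) give
\begin{equation}\label{eq:LR}
\E\big[|\mathcal E_{L^2T}|e^{4\kappa_1D_T}\big]\leq Ce^{C(\kappa_1+|t|^2)T}.
\end{equation}
If $\kappa_1$ and $t$ are small, this is integrable against $ae^{-aT}dT$. So $U_L(t)$ exists and $\norm{U_L(t)}_{\kappa_1}\leq C$.

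The chains started at $(q,y)$ and $(q+Le_i,y)$ can be given the same jumps, and hence the same likelihood ratio, until coordinate $i$ has decreased by more than $q_i-m_i$. Only paths on which this has happened contribute to $U_L^{(i)}-U_L$. On these paths, $\rho_i(x,x')\leq4D_T+C$. So \eqref{eq:LR} also gives $[U_L(t)]_{\kappa_1}\leq C$. A bounded family of kernels with holomorphic entries is holomorphic in norm, by Cauchy's estimates.

By Lemma \ref{lem:osc} and the choice of $a$,
\begin{equation}\label{eq:small}
\norm{U_L(0)}_0=1,\qquad\norm{(1-\Pi_{jL})U_L(0)}_0\leq\tfrac1{100}\quad\text{for }j=1,2,3.
\end{equation}
By Lemma \ref{lem:algebra}(ii) and Cauchy's estimate in $t$, we get $\norm{T_L(t)}_{\kappa_2}\leq1/2$ for small $\kappa_2$ and $t$, uniformly in $L$. Lemma \ref{lem:algebra}(i) then bounds $H_L$ in $\A_{\kappa_2}$.

Lastly, \eqref{eq:refine} gives
$$C_pK_L=(1-p^{-2})S_LV_LP_L+p^{-2}S_L(1-\Pi_{pL})V_LP_L.$$
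By \eqref{eq:small}, $\norm{C_pK_L(0)}_0\leq(1-p^{-2}+p^{-2}/100)\cdot\frac{100}{99}\leq\frac9{10}$. A second use of convexity and Cauchy's estimate gives the bound $19/20$ for small $t_0$ and small $\kappa\leq\kappa_2/2$.
\end{proof}

From now on, $\kappa$ and $t_0$ are fixed, and $\Ban\doteq H^\infty(\D;\A_\kappa)$.

\subsection{Convergence to the Brownian kernel}

For functions on $G$, let $S_*$ be restriction to $\Lat$. Define $P_{*,s}$, $P_*$ and $\Pi_*$ as before, with a point of $G$ in place of $q/L$. For real $t$, let
$$U_*(t)g(x)\doteq\int_0^\infty ae^{-au}\,\E_xg(Z(u))\,du,$$
where $Z$ is the RBM with drift $b(t)$. Put $T_*\doteq(1-\Pi_*)U_*$ and $V_*\doteq U_*(1-T_*)^{-1}$.

\begin{prop}\label{prop:conv}
For real $t$ with $|t|_\infty<2t_0$, we have $\norm{U_*(t)}_\kappa\leq C$ and $\norm{T_*(t)}_\kappa\leq1/2$. There is $H_*\in\Ban$, with $H_*(t,s)=S_*V_*(t)P_{*,s}$ for real $t$, such that
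$$\norm{H_L-H_*}_\Ban\leq CL^{-\gamma}.$$
\end{prop}

\begin{proof}
Let $t$ be real. For $g$ on $G$, put $\iota g(q,y)\doteq g(q/L)$, and let $\norm g_{BL}$ be the sum of its supremum and its Lipschitz constant. Then $\Pi_L\iota=\iota\Pi_*$. By Lemma \ref{lem:approx}(ii),
$$\norm{U_L\iota g-\iota U_*g}_\infty+\norm{T_L\iota g-\iota T_*g}_\infty\leq CL^{-\gamma}\norm g_{BL}.$$
Since $\Gamma$ is Lipschitz, $U_*$ and $T_*$ are bounded for $\norm\cdot_{BL}$. So their rows are weak limits of rows of $U_L$ and $T_L$. The first assertion follows from lower semicontinuity of total variation.

Telescoping gives
$$\norm{U_LT_L^n\iota g-\iota U_*T_*^ng}_\infty\leq\min\big(C^{n+1}L^{-\gamma},2^{1-n}\big)\norm g_{BL}.$$
Summing over $n$, we get $\norm{V_L\iota g-\iota V_*g}_\infty\leq CL^{-\gamma}\norm g_{BL}$, with a smaller $\gamma$. Apply this to $g=P_{*,s}1_{\{x'\}}$. It shows that every entry of $H_L(t,s)-S_*V_*(t)P_{*,s}$ is $O(L^{-\gamma})$, uniformly for real $t$.

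For $L'\geq L$, each entry of $H_L-H_{L'}$ is thus bounded and holomorphic on $2\D$, and is $O(L^{-\gamma})$ for real $t$. By the two-constants theorem, applied to one coordinate of $t$ at a time, it is $O(L^{-\gamma})$ on $\D$, with a smaller $\gamma$. Lemmas \ref{lem:bounds} and \ref{lem:algebra}(iii) now give $\norm{H_L-H_{L'}}_\Ban\leq CL^{-\gamma}$. Let $L'\to\infty$.
\end{proof}

We write $K_*(t)\doteq H_*(t,0)$. The kernel $K_*(0)$ depends only on $\Sigma$ and $R$.

\section{The renormalization map}\label{sec:rg}

\subsection{An exact recursion}

On the open set of $H\in\Ban$ with $\sup_t\norm{C_pH(t,0)}_\kappa<1$, define
\begin{equation}\label{eq:RG}
\RG_p(H)(t,s)\doteq p^{-2}\,\bar S_p\,\big(1-H(t/p,0)C_p\big)^{-1}H(t/p,s/p)\,\bar P_{p,s}.
\end{equation}
The inverse exists because $(1-KC_p)^{-1}=1+K(1-C_pK)^{-1}C_p$. This map makes no reference to the network.

\begin{lem}\label{lem:rg}
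The map $\RG_p$ takes values in $\Ban$ and is holomorphic. For large $L$ we have $\RG_p(H_L)=H_{pL}$. Moreover, $\RG_p(H_*)=H_*$ and the derivative $D\RG_p(H_*)$ is compact.
\end{lem}

\begin{proof}
Put $\G=\G_{t/(pL)}$, $V_L=V_L(t/p)$, $K_L=K_L(t/p)$ and $V_{pL}=V_{pL}(t)$. By \eqref{eq:refine},
$$a_{pL}\Pi_{pL}-\G=(a_L\Pi_L-\G)-a_LP_LC_pS_L.$$
Multiply on the left by $a_L^{-1}S_LV_L$ and on the right by $V_{pL}$. By \eqref{eq:V}, this gives
$$p^{-2}S_LV_L=(1-K_LC_p)S_LV_{pL}.$$
Solve for $S_LV_{pL}$, and multiply by $\bar S_p$ on the left and by $P_{pL,s}=P_{L,s/p}\bar P_{p,s}$ on the right. The result is $H_{pL}=\RG_p(H_L)$.

Next, regard a kernel $X\in\A_\kappa$ as a kernel on $\Lat$ at scale $p$. Its norm $\norm X_{p\kappa}$ at that scale equals the original $\norm X_\kappa$. Its seminorm $[X]_{p\kappa}$ at that scale is at most $C$ times the original $[X]_\kappa$, since a shift by $pe_i$ consists of $p$ unit shifts. At scale $p$, the kernels $C_p$, $\bar S_p$ and $\bar P_{p,s}$ have bounded range and commute with the shifts. By Lemma \ref{lem:algebra}(i), the right side of \eqref{eq:RG} therefore lies in $\A_{p\kappa}$. It is also defined for all $(t,s)\in p\D$.

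Thus $\RG_p$ is a holomorphic map into $H^\infty(2\D;\A_{2\kappa})$. This space is compactly included in $\Ban$. Indeed, on its unit ball the Taylor series converge uniformly on $\D$, and each Taylor coefficient ranges over a relatively compact subset of $\A_\kappa$, by Lemma \ref{lem:algebra}(iv). So the derivative is compact. Finally, $H_*$ is in the domain of $\RG_p$ by Lemma \ref{lem:bounds}, and it is a fixed point by Proposition \ref{prop:conv}.
\end{proof}

\subsection{The set of exponents}

Write $K\doteq K_*(0)$ and $M_p\doteq p^{-2}\bar S_p(1-KC_p)^{-1}$. Consider the two linear operators
\begin{equation}\label{eq:ops}
X\mapsto M_pX(1-C_pK)^{-1}\bar P_p,\qquad X\mapsto M_pX\bar P_p.
\end{equation}
As in the last proof, they map $\A_{\kappa'}$ boundedly into $\A_{2\kappa'}$ for every $\kappa'\leq\kappa$. So they are compact on $\A_\kappa$. Also, an eigenvector in $\A_{\kappa'}$ with a nonzero eigenvalue belongs to $\A_\kappa$. Hence their nonzero eigenvalues do not depend on $\kappa$, and are determined by $\Sigma$ and $R$.

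Consider the numbers $p^{-n}\mu$, where $n\geq0$ is an integer and $\mu$ is an eigenvalue of one of the operators \eqref{eq:ops}. Let $\Sg_p$ be the multiplicative semigroup generated by those of them with modulus in $(0,1)$. It has finitely many elements outside each neighborhood of zero. Define
\begin{equation}\label{eq:Lambda}
\Lambda\doteq\{\lambda\in\C:2^{-\lambda}\in\Sg_2\text{ and }3^{-\lambda}\in\Sg_3\}.
\end{equation}
This set lies in $\{\Re\lambda>0\}$ and is closed under addition. Since $\log2/\log3$ is irrational, the pair $(2^{-\lambda},3^{-\lambda})$ determines $\lambda$. So $\Lambda$ has finitely many points in each half plane $\{\Re\lambda\leq A\}$.

\begin{lem}\label{lem:spec}
Every eigenvalue $\mu$ of $D\RG_p(H_*)$ with $0<|\mu|<1$ belongs to $\Sg_p$.
\end{lem}

\begin{proof}
Let $X(t,s)$ be the lowest nonzero homogeneous term, of degree $n$, in the Taylor series of an eigenvector. Differentiating \eqref{eq:RG} and comparing terms of degree $n$ gives
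$$p^n\mu X(t,s)=M_p\big[X(t,s)+X(t,0)C_p(1-KC_p)^{-1}K\big]\bar P_p.$$
If $X(t,0)\neq0$ for some $t$, then $p^n\mu$ is an eigenvalue of the first operator in \eqref{eq:ops}. Otherwise, it is an eigenvalue of the second.
\end{proof}

\subsection{Expansion of the orbit}

By an \emph{$\Sg_p$-sum} we mean a finite sum $\sum_{\mu\in\Sg_p}c_\mu(n)\mu^n$, where the $c_\mu$ are polynomials with coefficients in a Banach space. A continuous polynomial map without constant term sends $\Sg_p$-sums to $\Sg_p$-sums. The argument below is the classical one for orbits that converge geometrically to a fixed point.

\begin{prop}\label{prop:orbit}
For every $\rho\in(0,1)$ there is an $\Sg_p$-sum $s_n$ such that $H_{p^n}=H_*+s_n+O(\rho^n)$ in $\Ban$.
\end{prop}

\begin{proof}
Put $y_n\doteq H_{p^n}-H_*$ and $T\doteq D\RG_p(H_*)$. By Proposition \ref{prop:conv}, $y_n=O(\vartheta^n)$ for some $\vartheta<1$. So the claim holds for $\rho=\vartheta$, with $s_n=0$. It suffices to show that if it holds for some $\rho\leq\vartheta$, then it holds for $\sqrt\vartheta\rho$.

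For large $n$ we have $y_{n+1}=Ty_n+N(y_n)$, where $N$ is holomorphic and vanishes to second order at zero. Both $y_n$ and $s_n$ are $O(\vartheta^n)$, so $N(y_n)-N(s_n)=O((\vartheta\rho)^n)$. Replace $N$ by a Taylor polynomial of high enough degree. This gives an $\Sg_p$-sum $g_n$ with
$$y_{n+1}=Ty_n+g_n+O((\vartheta\rho)^n).$$

There is an $\Sg_p$-sum $\tilde s_n$ such that $\tilde s_{n+1}=T\tilde s_n+g_n$. To see this, take a term $c(n)\mu^n$ of $g_n$. We need a polynomial $\tilde c$ with $(\mu-T)\tilde c+\mu\partial\tilde c=c$, where $\partial$ is the forward difference. Since $T$ is compact and $\mu\neq0$, the space splits into two invariant parts, on which $\mu-T$ is respectively invertible and nilpotent. On the first, solve by a finite Neumann series in $\partial$. On the second, solve by a finite Neumann series in $\mu-T$, using summation as a right inverse of $\partial$.

The difference $z_n\doteq y_n-\tilde s_n$ tends to zero and satisfies $z_{n+1}=Tz_n+O((\vartheta\rho)^n)$. Choose $\rho'\in(\vartheta\rho,\sqrt\vartheta\rho)$ so that $T$ has no spectrum of modulus $\rho'$. On the spectral subspace for moduli less than $\rho'$, summing the recursion forward shows that $z_n$ is $O(\rho'^n)$. The complementary subspace is finite dimensional. There, summing backward from infinity shows that $z_n$ equals $T^nz+O(\rho'^n)$ for some $z$. Since $T^nz\to0$, it involves only eigenvalues of modulus less than one. By Lemma \ref{lem:spec}, it is an $\Sg_p$-sum. Hence $y_n=\tilde s_n+T^nz+O(\rho'^n)$ has the required form.
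\end{proof}

\section{Stationary distributions: Proof of the main result}\label{sec:proof}

\subsection{The stationary law in terms of the effective kernel}

Fix $\beta_0$ and $\theta_0$ as in Theorem \ref{thm:main}. Take $W$ and $\delta_1$ from Proposition \ref{prop:ergodic}, for the drift $b(\beta_0)$. Choose $\tau_0>0$ so small that $2\tau_0(\beta_0,\theta_0)\in\D$ and that
$$w\doteq\exp(\delta_1\tau_0W/3)\qquad\text{satisfies}\qquad w(x')\leq e^{\kappa|x-x'|}w(x).$$
Let $B_w(G)$ and $B_w(\Lat)$ be the spaces of Borel functions with norm $\sup|g|/w$. A kernel $X$ acts on these spaces with norm at most $\norm X_\kappa$. Let $\delta_0$ be evaluation at the origin, so that $\one\delta_0$ is the rank one operator $h\mapsto h(0)\one$.

\begin{lem}\label{lem:invert}
For $\tau\in[\tau_0/3,\tau_0]$, the operator $1-K_*(\tau\beta_0)+\one\delta_0$ is invertible on $B_w(\Lat)$.
\end{lem}

\begin{proof}
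We omit the subscript $*$ and the argument $\tau\beta_0$. If $Z$ is the RBM with drift $b(\beta_0)$, then $\tau^{-1}Z(\tau^2\cdot)$ is the RBM with drift $b(\tau\beta_0)$. Since $W$ is homogeneous, Proposition \ref{prop:ergodic} holds for the latter process with the weight $w$. Therefore, on $B_w(G)$, the kernel of $1-U$ consists of the constants, and its range consists of the functions with stationary mean zero. Indeed, for such a function $g$, a preimage is $g+a\int_0^\infty\E_\cdot g(Z(u))\,du$, computed for that process.

The operator $1-U(1-\Pi)$ is invertible because $1-(1-\Pi)U$ is, and
\begin{equation}\label{eq:factor}
1-U=\big(1-U(1-\Pi)\big)\big(1-(VP)S\big).
\end{equation}
So $1-(VP)S$ has a one-dimensional kernel and cokernel. The same is then true of $1-S(VP)=1-K$, whose kernel must consist of the constants. If $(1-K)h=\one$, then $(1-VPS)VPh=\one$, and \eqref{eq:factor} gives $(1-U)VPh=\one$, which is impossible. Thus $\one$ is not in the range of $1-K$. It follows that $1-K+\one\delta_0$ is injective, and it has index zero.
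\end{proof}

Choose a polydisc $\Op$ about $(\beta_0,\theta_0)$ so small that the following hold for $(\beta,\theta)\in\Op$ and $\tau\in[\tau_0/3,\tau_0]$:
\begin{itemize}
\item $\tau(\beta,\theta)$ stays in a compact subset of $\D$;
\item $|\mathsf e_{\tau\theta}|\leq w^{1/2}$;
\item $1-K_*(\tau\beta)+\one\delta_0$ has a uniformly bounded inverse on $B_w(\Lat)$;
\item $\beta$ is stable if it is real.
\end{itemize}
For $H$ near $H_*$ in $\Ban$, define
$$\Phi_\tau(H)(\beta,\theta)\doteq\delta_0\big(1-H(\tau\beta,0)+\one\delta_0\big)^{-1}H(\tau\beta,\tau\theta)\,\mathsf e_{\tau\theta}.$$
The maps $\Phi_\tau$ take values in $H^\infty(\Op;\C)$. They are holomorphic and uniformly bounded on a common neighborhood of $H_*$, and depend continuously on $\tau$.

\begin{lem}\label{lem:rep}
Part 1 of Theorem \ref{thm:main} holds. For large $L$ and all $\tau\in[\tau_0/3,\tau_0]$,
$$f_{\tau/L}=\Phi_\tau(H_L),\qquad f_0=\Phi_\tau(H_*).$$
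\end{lem}

\begin{proof}
Let $\beta$ be real, and omit the subscript $L$ and the argument $\tau\beta$. The operator $1-K+\one\delta_0$ on $B_w(\Lat)$ is the adjoint of the same kernel acting on measures that integrate $w$. So it is invertible on those measures as well, and $\hat\pi\doteq\delta_0(1-K+\one\delta_0)^{-1}$ is a signed measure with $|\hat\pi|(w)<\infty$. From $K\one=\one$ we get $\hat\pi\one=1$, and then $\hat\pi K=\hat\pi$.

Set $\pi\doteq\hat\pi SV$. This signed measure has mass one and integrates $w(q/L)$. We have $\pi\Pi=\hat\pi KS=\hat\pi S$. Since $V=U+V(1-\Pi)U$, it follows that
$$\pi=\hat\pi SU+\pi(1-\Pi)U=\pi U.$$
So $\pi$ is invariant for the network, and hence so are its positive and negative parts.

By Lemma \ref{lem:osc} with $\omega$ small, any two states lead to a common state when $\zeta=0$. The same holds for small $\zeta$, since the possible jumps are the same. So there is at most one stationary law, and $\pi$ must be that law. By \eqref{eq:exp},
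$$f_{\tau/L}(\beta,\theta)=\pi P_{L,\tau\theta}\mathsf e_{\tau\theta}=\hat\pi H_L(\tau\beta,\tau\theta)\mathsf e_{\tau\theta}=\Phi_\tau(H_L)(\beta,\theta).$$
The same computation applies to the RBM with drift $b(\tau\beta)$, whose stationary law is the image of $\pi_\beta$ under $x\mapsto x/\tau$. It gives $f_0=\Phi_\tau(H_*)$. These formulas provide the holomorphic extensions to $\Op$, which are unique by the identity theorem.
\end{proof}

\subsection{Comparison of the two bases}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It remains to prove part 2. Fix $A>0$ and $p\in\{2,3\}$. Write $\ve=\tau p^{-n}$, with $\tau\in(\tau_0/p,\tau_0]$. Insert Proposition \ref{prop:orbit}, with $\rho=p^{-A}$, into a Taylor polynomial of $\Phi_\tau$ at $H_*$ of high enough degree. By Lemma \ref{lem:rep}, $f_\ve-f_0$ is an $\Sg_p$-sum, with coefficients continuous in $\tau$, up to an error $O(\ve^A)$.

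Put $u\doteq\log(1/\ve)=n\log p-\log\tau$. Then $\tau$ is a function of $u$ with period $\log p$. For each $\mu\in\Sg_p$, choose $\lambda_\mu$ with $p^{-\lambda_\mu}=\mu$. Substituting for $n$, we obtain a finite sum
\begin{equation}\label{eq:periodic}
f_\ve=f_0+\sum_{\mu\in\Sg_p}\sum_{k\geq0}u^ke^{-\lambda_\mu u}g_{\mu,k}(u)+O(e^{-Au}).
\end{equation}
Each $g_{\mu,k}$ has values in $H^\infty(\Op;\C)$, and is bounded, right continuous and periodic with period $\log p$. Collect the terms of \eqref{eq:periodic} in the form $u^ke^{-\sigma u}G^{(p)}_{\sigma,k}(u)$, where
$$G^{(p)}_{\sigma,k}(u)\doteq\sum_{\mu:\,\Re\lambda_\mu=\sigma}e^{-(\lambda_\mu-\sigma)u}g_{\mu,k}(u).$$

We claim that, for $\sigma<A$, the functions $G^{(2)}_{\sigma,k}$ and $G^{(3)}_{\sigma,k}$ are equal, and are finite linear combinations of the functions $e^{-i\omega u}$ with $\sigma+i\omega\in\Lambda$. Order the finitely many pairs $(\sigma,k)$ by increasing $\sigma$ and then by decreasing $k$, and suppose the claim holds for all earlier pairs. Subtracting the two versions of \eqref{eq:periodic} shows that $G^{(2)}_{\sigma,k}(u)-G^{(3)}_{\sigma,k}(u)\to0$ as $u\to\infty$. Hence the mean values
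$$\mathcal M(\omega)\doteq\lim_{N\to\infty}\frac1N\int_0^Ne^{i\omega u}G^{(p)}_{\sigma,k}(u)\,du,\qquad\omega\in\R,$$
do not depend on $p$. Computed with base $p$, $\mathcal M(\omega)$ vanishes unless $p^{-(\sigma+i\omega)}$ is some $\mu\in\Sg_p$. In that case it is a Fourier coefficient of $g_{\mu,k}$, and every Fourier coefficient of $g_{\mu,k}$ arises in this way. Therefore $\mathcal M(\omega)$ vanishes unless $\sigma+i\omega\in\Lambda$, which allows only finitely many $\omega$. So each $g_{\mu,k}$ with $\Re\lambda_\mu=\sigma$ is a trigonometric polynomial, and $G^{(p)}_{\sigma,k}(u)=\sum_\omega\mathcal M(\omega)e^{-i\omega u}$ for both values of $p$. This proves the claim.

Thus the part of \eqref{eq:periodic} with $\sigma<A$ has the form $\sum_{\lambda\in\Lambda,\,\Re\lambda<A}\ve^\lambda c_\lambda(\log\ve)$, and the rest is $O(\ve^{A'})$ for every $A'<A$. The same mean value argument shows that the polynomials $c_\lambda$ do not depend on $A$. Since $A$ is arbitrary, the proof is complete.
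\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:approx}}\label{apdx:approx}

Define $\ell$ and $N$ by
$$R\ell(u)\doteq\frac1L\int_0^{L^2u}v(Q,Y)\,ds,\qquad N(u)\doteq\frac1L\Big[Q+\chi(Y)\Big]_0^{L^2u}-R\ell(u).$$
By Assumption \ref{ass:drift}, $\ell_i$ is nondecreasing and increases only when $Q_i<m_i$. Hence $(Q(L^2\cdot)-m)^+/L$ is the image under $\Gamma$ of a path that differs from $X_L(0)+N$ by $O(1/L)$. By Assumption \ref{ass:lip},
\begin{equation}\label{eq:sp}
\sup_u|X_L-\Gamma(X_L(0)+N)|\leq\frac CL,\qquad D_T+|\ell(T)|\leq C\sup_{u\leq T}|N(u)|+\frac CL.
\end{equation}
The process $N$ has jumps of size $O(1/L)$ at rate $O(L^2)$. Its drift is $L\sum(r_{t/L}-r_0)\Delta=O(1)$. The exponential martingale inequality and \eqref{eq:sp} now give (i). When $I(Q)\neq\emptyset$, $|\ell|$ grows at rate at least $cL$. So \eqref{eq:sp} also gives
\begin{equation}\label{eq:bdry}
\E\int_0^11\{I(Q(L^2u))\neq\emptyset\}\,du\leq C/L.
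\end{equation}

Let $B$ be a Brownian motion with drift $b(t)$ and covariance $\Sigma$. We claim that for $h\leq1$,
\begin{equation}\label{eq:onestep}
|\E g(N(h))-\E g(B(h))|\leq C\norm g_{C^4}/L.
\end{equation}
Assume $\norm g_{C^4}\leq1$, and put $g(u,x)\doteq\E g(x+B(h-u))$. By Taylor's formula, the drift of $g(u,N(u))$ is $O(1)$. When $I(Q)=\emptyset$ and the phase is $y$, this drift equals
$$(b_y-b(t))\cdot\nabla g+\tfrac12\operatorname{tr}\big((\Sigma_y-\Sigma)D^2g\big)+O(1/L),$$
where $b_y$ and $\Sigma_y$ have $\varpi$-averages $b(t)$ and $\Sigma$. The displayed main term has $\varpi$-mean zero. So there is a corrector $g_1(u,x,y)$, a linear combination of first and second derivatives of $g$, that the generator of the free phase process maps to the negative of this term. The drift of $g+L^{-2}g_1$ along the process is then $O(1/L)$ when $I(Q)=\emptyset$, and $O(1)$ otherwise. Together with \eqref{eq:bdry}, this proves \eqref{eq:onestep}.

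For (ii), take $h\doteq L^{-1/20}$ and $n\doteq\lceil T/h\rceil$. Replace $N$ and $B$ by the step paths that agree with them at multiples of $h$. On one step, the oscillation of either process has fourth moment $O(h^2)$. So the replacement changes the expectation of $\varphi\circ\Gamma$ by at most $C(nh^2)^{1/4}$. We are left with a bounded function of $n$ increments that is $C$-Lipschitz in each. Mollify it in each increment at scale $h^2$. This costs $Cnh^2$, and makes its $C^4$ norm in each increment at most $Ch^{-6}$.

Now replace the increments of $N$ by independent increments of $B$, one at a time and starting from the last. By the Markov property and \eqref{eq:onestep}, this costs at most $Cnh^{-6}/L$. With \eqref{eq:sp}, the total error is at most $C(1+T)L^{-1/80}$. \qed

\section{The tandem network: Proof of Proposition \ref{prop:tandem}}\label{apdx:tandem}

This network is a case of Example \ref{ex:gjn}, with
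$$d_1=\begin{pmatrix}1\\-1\end{pmatrix},\qquad d_2=\begin{pmatrix}0\\1\end{pmatrix},\qquad\Sigma=\begin{pmatrix}1+\varsigma&-1\\-1&2\end{pmatrix},\qquad b=\begin{pmatrix}-1\\0\end{pmatrix}.$$
It is irreducible on $\X$. The map $\Sigma^{-1/2}$ takes $G$ to a wedge of angle $\arctan\varrho$. The images of $d_1$ and $d_2$ make angles $\vartheta_1=\arctan(\varsigma/\varrho)$ and $\vartheta_2=-\arctan(1/\varrho)$ with the inward normals, counted positive toward the vertex. So \eqref{eq:alpha} is the parameter of Varadhan and Williams \cite{VW}. Let $h$ be their function $r^\alpha\cos(\alpha\varphi-\vartheta_1)$, in polar coordinates of the wedge, regarded as a function on $G\setminus\{0\}$. It is positive and homogeneous of degree $\alpha$, and its gradient does not vanish. It satisfies $\operatorname{tr}(\Sigma D^2h)=0$, and $d_i\cdot\nabla h=0$ on $F_i$.

Let $\nu\in(0,1)\setminus\{\alpha\}$, and let $\sigma$ be the sign of $\nu-\alpha$. For small $\eta>0$, the function $\psi\doteq h^{\nu/\alpha}+\sigma\eta(2x_1+x_2)^\nu$ is smooth on a conic neighborhood of $G\setminus\{0\}$ and is comparable to $|x|^\nu$. Moreover,
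$$\sigma\operatorname{tr}(\Sigma D^2\psi)\geq c|x|^{\nu-2}\text{ on }G,\qquad\sigma\,d_i\cdot\nabla\psi\geq c|x|^{\nu-1}\text{ on }F_i.$$
Put $\Psi(q,y)\doteq\psi(q+\chi(y))+\psi_1(q,y)$, where $\psi_1=O(|q|^{\nu-2})$ is the phase corrector of Appendix \ref{apdx:approx}, with $t=0$. By Taylor's formula, for large $|q|$,
$$\G_\ve\Psi=\begin{cases}\frac12\operatorname{tr}(\Sigma D^2\psi)+O(|q|^{\nu-3}+\ve|q|^{\nu-1})&\text{if }q\geq\one,\\ d_i\cdot\nabla\psi+O(|q|^{\nu-2}+\ve|q|^{\nu-1})&\text{if }q\in F_i.\end{cases}$$
Fix $0<\nu_-<\alpha<\nu_+<1$. There are $r_1,\delta>0$ such that, for both exponents,
\begin{equation}\label{eq:lyap}
\sigma\,\G_\ve\Psi\geq c|q|^{\nu-2}\qquad\text{for }r_1\leq|q|\leq\delta/\ve.
\end{equation}

Let $\mathcal C\doteq\{|q|\leq r_1\}$ and $\mathcal D\doteq\{|q|\leq\delta'/\ve\}$, where $\delta'$ is small compared with $\delta$. Let $o\doteq(0,y_0)$, and let $\mathcal T$ be the expected time spent in $\mathcal D$ during one excursion from $o$. The stationary mass of $\mathcal D$ is bounded below, by Theorem \ref{thm:main} and because the stationary RBM charges every neighborhood of the origin. By irreducibility, the stationary masses of $o$ and $\{q=0\}$ are comparable, uniformly in $\ve$. So $\P(Q=0)$ is comparable to $1/\mathcal T$.

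For a lower bound on $\mathcal T$, use $\nu_+$. With probability at least $c$, the excursion reaches a fixed state at which $\Psi$ exceeds twice its maximum at the entrance to $\mathcal C$. From there, \eqref{eq:lyap} and optional stopping show that it reaches $\{|q|\geq\delta'/(2\ve)\}$ before $\mathcal C$ with probability at least $c\ve^{\nu_+}$. By Lemma \ref{lem:approx}, it then spends expected time at least $c\ve^{-2}$ in $\mathcal D\setminus\mathcal C$. Hence $\mathcal T\geq c\ve^{\nu_+-2}$.

For an upper bound, use $\nu_-$. Start from a state in $\mathcal D\setminus\mathcal C$, and stop on reaching $\mathcal C$ or $\{|q|>\delta/\ve\}$. By \eqref{eq:lyap}, this takes expected time at most $C|q|^{\nu_-}\ve^{\nu_--2}$. The second alternative has probability at most $C(\ve|q|)^{\nu_-}$, which is at most $1/2$ if $\delta'$ is small. By the strong Markov property, the expected time in $\mathcal D$ before hitting $\mathcal C$ is at most $C\ve^{-2}$ from any state. It is therefore at most $C\ve^{\nu_--2}$ from a state adjacent to $\mathcal C$. By irreducibility, an excursion from $o$ makes a bounded expected number of visits to $\mathcal C$. Hence $\mathcal T\leq C\ve^{\nu_--2}$.

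Letting $\nu_\pm\to\alpha$ gives $\P(Q=0)=\ve^{2-\alpha+o(1)}$. This probability has a complete expansion by Corollary \ref{cor:sens}. Let $\sigma_0$ be the least real part of an exponent with a nonzero coefficient. Then the probability is $O(\ve^{\sigma_0-\eta})$ and is not $O(\ve^{\sigma_0+\eta})$, for every $\eta>0$. So $\sigma_0=2-\alpha$. \qed

\end{document}
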